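# Shortcut Sets of Diameter $n^{1/3}$ with Almost-Linear Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two players share the edges of an $n$-node directed graph and want to agree on a shortcut set that reduces its diameter to $D$. Bodwin and Samborska gave a protocol using $\tilde O(n^2/D^2)$ bits for $D\le n^{1/3}$. At $D=n^{1/3}$ this is $\tilde O(n^{4/3})$, against a lower bound of $\Omega(n)$. We close the polynomial gap: $O(n^{1+\epsilon})$ bits suffice for every $\epsilon>0$.

For smaller polynomial $D$, we use polynomially fewer than $n^2/D^3$ bits and edges, which also improves the size bound of Kogan and Parter. As a corollary, any $n^{2/3}$ demand pairs have a reachability preserver of almost-linear size. The main ingredient is a partition theorem for posets, proved by a multiscale entropy argument.

## 1 Introduction

A shortcut set makes a directed graph shallow without changing which vertices reach which.

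**Definition 1** ([Tho92]). A *$D$-shortcut set* of a directed graph $G$ is a set $H$ of edges from its transitive closure such that every reachable pair is at distance at most $D$ in $G\cup H$.

Shortcut sets are the standard route to low-depth reachability algorithms [UY91, Fin18, JLS19]. Random sampling gives size $\tilde O(n^2/D^2)$, and Kogan and Parter [KP22] improved this to $\tilde O(n^2/D^3)$ for $D\le n^{1/3}$. Bodwin and Samborska studied the cost of agreeing on a shortcut set when Alice holds $E_A$, Bob holds $E_B$, and $G=(V,E_A\cup E_B)$.

**Theorem 2** ([BS26]). For $D\le n^{1/3}$, a $D$-shortcut set of size $\tilde O(n^2/D^3)$ can be found with $\tilde O(n^2/D^2)$ bits. For every fixed integer $c\ge1$ and every $D$ below a small constant times $n$, finding a $D$-shortcut set of any size with error at most $1/3$ takes $\Omega(n^{2c/(c+1)}/D^{c-1})$ bits.

### 1.1 Our Results

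Define
$$
f(\delta)=\begin{cases}1 & \delta\ge 1/3,\\ \tfrac32(1-\delta) & 1/5\le\delta\le1/3,\\ 2-2\sqrt{\delta(1-\delta)} & \delta\le 1/5.\end{cases}
$$

**Theorem 3 (Main Result).** Fix $\epsilon>0$. For every $D=n^\delta$ with $0\le\delta\le1$, there is a randomized protocol that always uses $O(n^{f(\delta)+\epsilon})$ bits and outputs a set of $O(n^{f(\delta)+\epsilon})$ edges. With high probability, this set is a $D$-shortcut set.

| Exponent of $n$ | $\delta=1/3$ | $\delta=1/4$ | $\delta=1/5$ | $\delta\to0$ |
|---|---|---|---|---|
| Bits [BS26] | $4/3$ | $3/2$ | $8/5$ | $2-2\delta$ |
| Size [KP22] | $1$ | $5/4$ | $7/5$ | $2-3\delta$ |
| **Bits and size, Theorem 3** | $1$ | $9/8$ | $6/5$ | $2-2\sqrt\delta+O(\delta)$ |
| Lower bound on bits [BS26] | $1$ | $13/12$ | $17/15$ | $2-2\sqrt{2\delta}+O(\delta)$ |

By Theorem 2 with $c=1$ and $c=2$, the communication exponent is optimal for $\delta\ge1/3$, and almost-linear communication is possible exactly in this range. For $0<\delta<1/3$ we have $f(\delta)<2-3\delta$, so the size bound is new even without a limit on communication.

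A *reachability preserver* is a subgraph that preserves reachability for $p$ given pairs.

**Corollary 4.** Fix $\epsilon>0$. Any $p$ pairs have a reachability preserver with $O(n^{1+\epsilon})$ edges if $p\le n^{2/3}$, and with $O((np)^{3/5+\epsilon})$ edges if $n^{2/3}\le p\le n$.

The previous bound was $O(n+n^{3/4}p^{1/2}+n^{2-\sqrt2+o(1)}p^{1/\sqrt2})$ [BHT23, BL24]. The threshold $n^{2/3}$ is optimal, by the lower bound $\Omega(n^{2/3}p^{1/2})$ of [AB18].

Three limitations remain. For $\delta<1/3$ the bounds still do not match. At $\delta=1/3$ our size is $n^{1+\epsilon}$ rather than $\tilde O(n)$. Finally, we use unbounded local computation and claim no running time.

### 1.2 Other Related Work

Our protocol builds on the pivot recursion of Fineman [Fin18] and Jambulapati, Liu and Sidford [JLS19], which reaches diameter $n^{1/2+o(1)}$. That bound has been improved for dense graphs [ABPS26]. Exponent $1/3$ has been reached for estimating the diameter, without constructing shortcuts [TY26]. Our splitting lemma uses Cohen's least-rank procedure [Coh97].

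The analysis borrows several ideas. Passing to a denser neighborhood of a path appears in [BHT23, BL24]. Working in an extremal counterexample is inspired by the Kakeya literature, for example [WZ22]. Our entropy inequality follows local entropy averages [HS12] and Guth's use of Loomis–Whitney at many scales [Gut15]. It concerns a configuration known as a monotonic matrix, or tripod packing; see [GL21].

## 2 Technical Overview

### 2.1 The Protocol

The players search from a few random pivots and recurse. A path with a pivot between its endpoints is shortcut immediately. Call the other paths *thin*.

In [JLS19], cutting a thin path into $N$ pieces shrinks the subproblems by about $N^2$, which leads to diameter $\sqrt n$. We obtain $N^{3-\epsilon}$ by letting each vertex join $N^\epsilon$ subproblems. To see why overlap helps, consider the rows and columns of a directed grid. A single partition achieves only $N^2$. With one partition into rows and another into columns, each of these paths is left uncut by one of the two.

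### 2.2 Why the Exponent Is Three

Suppose the best exponent were below $3$, and take an extremal instance. We first find nested classes of paths, each lying in much thinner cells than its parent. Sampling from these classes gives a tree of paths, each with a monotone function that is locally constant along it.

Next we attach a bounded height parameter to each node of the tree. It increases down the tree, so somewhere it barely changes. There, the functions of the two children grow at nearly proportional rates along a common chain. The chain supplies one dimension, and the paths of the two children supply two more. This contradicts the assumed exponent.

## 3 Preliminaries

The players share randomness. By [BS26, Appendix B.1], they can find the strongly connected components with $\tilde O(n)$ bits. A $D_0$-shortcut set of the condensation lifts to a $(3D_0+2)$-shortcut set with $O(n)$ more edges. So we assume that $G$ is acyclic.

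The players *search* from a vertex by announcing edges to newly reached vertices, at $O(\log n)$ bits per vertex. To *use $z$ as a pivot* in $G[T]$, they search forward and backward from $z$ and add a shortcut between $z$ and each vertex found. We fix one path for each reachable pair. High-probability statements refer to these paths and their pieces. Whenever a size bound fails, the players abort, so all cost bounds are deterministic.

**Lemma 5 (Bridging).** After using a set of pivots, every path of $G[T]$ splits into a prefix, a middle and a suffix, each possibly empty. The ends of the middle are within two hops. Neither of the other parts has a pivot $z$ with $u\leadsto z\leadsto v$, where $u,v$ are its ends.

*Proof.* Among pairs $u,v$ on the path with $u\leadsto z\leadsto v$ for some pivot $z$, take $u$ earliest and then $v$ latest. These are the ends of the middle. ∎

**Marked posets.** A *marked poset* is a finite poset with some elements marked. Each mark has the same measure, other elements have measure zero, and the total measure $\mu$ is at most $1$. Write $[u,v]=\{z:u\le z\le v\}$.

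A chain is *thin* if the interval between its ends has no mark. A *segment* is a thin pair $u\le v$. An *$N$-path* is a thin chain $u_1\le v_1\le u_2\le\dots\le v_N$, viewed as $N$ segments. An *ordering* is a linear extension $\prec$. The *volume* of a segment under it is $\mu\{z:u\preceq z\preceq v\}$.

An *ordered partition* has linearly ordered cells, with $\mathrm{cell}(u)\le\mathrm{cell}(v)$ whenever $u\le v$. It *cuts* a segment whose ends are in different cells. Its cells are convex, and they are intervals of some ordering. The *join* (common refinement) of ordered partitions is again one, ordered lexicographically.

To *cut an ordering at resolution $r$*, lay out the elements on a line with lengths given by $\mu$, and place a randomly shifted grid of spacing $r$. Each mark containing a grid point becomes its own cell; these cells meet no thin chain and are ignored. The runs between them form $O(1+1/r)$ cells of measure at most $r$, or $O(1+\mu(B)/r)$ cells if we cut only a set $B$. A segment of volume $x$ is cut with probability at most $x/r$.

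**Lemma 6 (Splitting).** Let $B$ be a convex set with at most $M$ marks. It has a random ordered partition in which the marks of each cell lie in an interval $[z,z']$ between two marks of $B$. A fixed chain meets $O(\log^2M)$ cells, except with probability $M^{-c}$ for any desired constant $c$. In $G[T]$, with any public set of marks, computing the partition costs $\tilde O(|T|)$ bits.

*Proof.* Rank the marks randomly. Group elements by the least-rank mark below them, with one group for elements having none. Along a chain, the group changes only at a record of a random permutation, hence $O(\log M)$ times. Repeat inside each group, using its marks above each element. To compute the groups, search from the marks in rank order and skip vertices already found. ∎

## 4 Shortcut Set Upper Bound

The protocol rests on the following theorem, proved in Section 5.

**Theorem 7 (Partition Theorem).** Fix $\epsilon>0$ and let $N$ be large. Consider a poset with at most $N^4$ marks and any distribution on its $N$-paths. There is an ordering under which a uniformly random segment of a random path has volume at most $N^{-3+\epsilon}$ with probability at least $N^{-\epsilon}$.

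We use two subroutines. The first handles diameter $n^{1/3+\epsilon}$.

**Lemma 8.** Fix $\epsilon>0$ and let $|T|\le s\le n$. With $O(|T|n^\epsilon)$ bits and shortcut edges, the players can reduce the diameter of $G[T]$ to $O(s^{1/3}n^\epsilon)$ with high probability.

The second reduces smaller diameters to this case. Fix a set $T$ and a path $\pi$ of $G[T]$. A *task* is a set $S\subseteq T$ with a size bound $s\ge|S|$. A *trace* of the task is a subset of $S\cap\pi$, not necessarily contiguous.

**Lemma 9.** Let $g\ge3$, let $\rho$ be a fixed negative power of $n$, and let $s\ge\rho^{-3g}$. Suppose the interval in $G[T]$ between the ends of $\pi$ has at most $\rho s$ vertices. With $\rho^{-O(g)}|T|$ bits, the players can replace a task $(S,s)$ by $\rho^{-O(g)}$ tasks in $\tilde O(1)$ groups. Each group has a parameter $b\in[\rho^{2g},O(\rho)]$ and size bound $O(bs)$.

With high probability, a trace of $S$ splits into traces of the new tasks, each obtained by intersecting it with a union of $\rho^{-O(g)}$ subpaths of $\pi$. Each group is of one of two kinds:

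- A *cell group* has total size at most $|S|$ and receives $\tilde O(b^{-1/g})$ traces.
- A *tube group* has total size $\tilde O(b^{-(g-2)/(g-1)}|S|)$ and receives $\tilde O(1)$ traces.

*Proof of Theorem 3 using Lemmas 8 and 9.* Let
$$\psi(x,y)=\max_{g\ge3}\ (x-gy)\frac{g-2}{g-1}.$$
This equals $(x-3y)/2$ for $x\le5y$ and $x-2\sqrt{y(x-y)}$ otherwise. Thus $f(\delta)=1+\psi(1,\delta)$ for $\delta\le1/3$. For $x\le1$ and $y\ge\epsilon/2$, the maximizer is at most $g_0=O(\epsilon^{-1/2})$ and $\psi$ has an $O_\epsilon(1)$-Lipschitz gradient.

Each task has a state $(x,y)$. Its size bound is $n^x$, and it aims for $n^y$ hops per trace. Start with $V$ in state $(1,y_0)$, where $y_0=\min\{\delta,1/3\}-3\epsilon$. A task is a *leaf* if $x\le3y$ or $y\le\epsilon$. In the first case apply Lemma 8 to $G[S]$. In the second, exchange all edges of $G[S]$ and add its transitive closure.

Otherwise apply Lemma 9 with the maximizing $g$ and $\rho=n^{-\epsilon_1}$, where $\epsilon_1$ is small in terms of $\epsilon$. Writing $b=n^{-\beta}$, a cell group gets state $(x-\beta,y-\beta/g)$ and a tube group gets state $(x-\beta,y)$. The depth is constant, so accumulated logarithmic factors are $n^{o(1)}$.

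We run these steps in *phases* of $r=\lceil\epsilon_1^{-1/2}\rceil$ steps, ending early at a leaf. A phase starts with $T=S$, and with each trace broken into its maximal subpaths. It first uses $\tilde O(\rho^{-2g_0r-1})$ random pivots. By Lemma 5, each path then reduces to two paths whose intervals are small enough for Lemma 9 throughout the phase. The whole phase costs $|T|\rho^{-O(g_0r)}$ bits and edges. Traces are also broken into subpaths at the leaves.

*Hops.* At the end of a phase, a trace consists of $\rho^{-O(g_0)}$ subpaths: the numbers of breakpoints from successive steps add. A branch has $O(1/\sqrt{\epsilon_1})$ phases, so this fragmentation costs a total factor $n^{O_\epsilon(\sqrt{\epsilon_1})}$. Hence at most $n^{y_0-y+O_\epsilon(\sqrt{\epsilon_1})}$ pieces of a path reach any group with second coordinate $y$. The path ends up with at most $n^{y_0+2\epsilon}$ hops, which is at most $D$ even after undoing the reduction to acyclic graphs.

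*Cost.* Let $n^{1+z+o(1)}$ bound the total size of the tasks with a given history of groups. A tube step raises $z$ by $\beta(g-2)/(g-1)$, and a cell step leaves it unchanged. For the current $g$, both preserve $z+(x-gy)(g-2)/(g-1)$. So each step raises $z+\psi$ by $O_\epsilon(\beta^2)$, and always
$$z+\psi(x,y)\le\psi(1,y_0)+O_\epsilon(\epsilon_1).$$
Also $\psi\ge-O_\epsilon(\epsilon_1)$ at every state. A leaf costs $n^\epsilon$ per vertex in the first case, and $n^x\le n^{\psi(x,y)+O(\sqrt\epsilon)}$ per vertex in the second. The total is $n^{f(\delta)+O(\sqrt\epsilon)}$. Rescale $\epsilon$. ∎

*Proof of Corollary 4.* Every shortcut edge is spanned by a path of announced edges. Keep all announced edges, together with an in-tree and an out-tree in each strongly connected component. Each demand then needs at most $D$ further edges. Take $D=n^{1/3}$ or $D=n^{3/5}p^{-2/5}$, respectively. ∎

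### 4.1 Implementation of Lemma 8

Let $N=\lceil n^\epsilon\rceil$ and $k=CN^3\log n$, with $C$ a large constant. On input $(T,s)$ the players proceed as follows.

1. Use each vertex as a pivot with probability $\min\{1,k/s\}$. If $s\le k$, stop.
2. Label each $v$ by $(A(v),B(v))$, the pivots that reach $v$ and those that $v$ reaches. Order labels by inclusion in the first coordinate and reverse inclusion in the second. Mark the labels of pivots, giving each measure $1/(2k)$.
3. Without communication, find the family of partitions in Claim 10.
4. Apply Lemma 6 to the vertices of each cell, with all vertices marked. Recurse on each part with size bound $CN^{-3+\epsilon}s$.

Reachability implies the order on labels, and the converse holds when either vertex is a pivot. So the prefix and suffix in Lemma 5 become thin chains of labels.

**Claim 10.** There are $O(N^\epsilon\log n)$ ordered partitions, with cells of measure at most $2N^{-3+\epsilon}$, such that every thin chain splits into at most $N$ consecutive pieces, each inside a cell.

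*Proof.* Apply the minimax theorem to Theorem 7, and cut the resulting random ordering at resolution $2N^{-3+\epsilon}$. Every $N$-path then has a segment that is uncut with probability at least $N^{-\epsilon}/2$. There are at most $n^2$ segments, so $O(N^\epsilon\log n)$ draws suffice to leave each such segment uncut at least once.

Split a thin chain greedily into maximal pieces. If there were more than $N$, the first elements of the first $N+1$ pieces would give an $N$-path whose segments are cut by every partition. ∎

If $u,v$ lie in one cell, their interval contains at most $4kN^{-3+\epsilon}$ pivots. By a Chernoff bound it has at most $CN^{-3+\epsilon}s$ vertices, which justifies step 4.

The recursion has constant depth $r$, with $N^{(3-\epsilon)r}=O(s)$. Each level multiplies the number of pieces of a path by $\tilde O(N)$ and the total size by $\tilde O(N^\epsilon)$. Each piece contributes $O(1)$ hops, and each vertex of a subproblem costs $\tilde O(k)$ bits and edges. This gives diameter $s^{1/3}n^{O(\epsilon)}$ at cost $|T|n^{O(\epsilon)}$. Rescale $\epsilon$. ∎

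### 4.2 Implementation of Lemma 9

Sample pivots from $S$ at rate $k/s$, where $k=C\rho^{-2g}\log n$, and search from them in $G[T]$. Define $A(v)$, $B(v)$ and $\mu$ as above.

It suffices to construct sets $S'\subseteq S$ in which $\mu[u,v]\le b$ for all $u,v\in S'$. By a Chernoff bound, their intervals contain $O(bs)$ vertices of $S$. We then apply Lemma 6 to $T$ with marks $S'$, and merge the parts of $S'$ into $O(1/b)$ tasks. All choices below depend only on labels, which change $O(k)$ times along $\pi$. This gives the claim about subpaths.

**The start of the trace.** Bucket vertices by $\lfloor\mu(B(v))/\rho\rfloor$. Call $v$ *light* if $\mu[u,v]\le\rho^g$ for every $u\in S$ in its bucket. The light vertices of the buckets form a cell group with $b=\rho^g$. It receives the trace up to its first non-light vertex $x$.

Choose $u$ in the bucket of $x$ with $\mu[u,x]>\rho^g$. Every later vertex $v$ satisfies
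$$\mu[u,v]\le\mu(B(u)\setminus B(x))+\mu[x,v]=O(\rho).$$
Split the rest of the trace into $O(\log n)$ pieces on which $\Delta/2<\mu[u,v]\le\Delta$, for dyadic $\Delta$.

For each $\Delta$, the players sample a set $R_\Delta$ of pivots at rate $\min\{1,C\log n/(\Delta k)\}$. With high probability, it contains a pivot $a$ between $u$ and the first vertex of the corresponding piece. Then $\mu[a,y]\le\Delta$, where $y$ is the last vertex of the piece.

**Tubes.** Put $\tau=\Delta^{1/(g-1)}$ and now bucket by $\lfloor\mu(A(v))/\tau\rfloor$. Let $A'(v)$ consist of the pivots of $A(v)$ in the bucket of $v$. Call $a\in A(v)$ *shallow for $v$* if it fails to reach more than half of $A'(v)$.

Each $z\in A'(v)$ has $\mu(A(v)\setminus A(z))\le\tau$. Averaging over $z$, the shallow pivots have measure at most $2\tau$. So the sets
$$\{v\in S: a\text{ is shallow for }v,\ \mu[a,v]\le\Delta\},\qquad a\in R_\Delta,$$
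contain each vertex $\tilde O(\tau/\Delta)$ times. They form a tube group with $b=\Delta$. One of them receives all vertices of the piece for which its pivot $a$ is shallow.

**The remaining vertices.** Let $b_i$ be the measure of $[a,y]$ in bucket $i$, so $\sum_ib_i\le\Delta$. A remaining vertex $v$ in bucket $i$ has $\mu(A'(v))\le2b_i$.

For each dyadic $b\in[\Delta\tau,4\Delta]$, form the group of sets $\{v\in\text{bucket }i:\mu(A'(v))\le b\}$. In each bucket, use the least $b\ge2b_i$. Then each $b$ is used in $O(\Delta/b)$ buckets; for the smallest $b$ this holds because there are $O(1/\tau)$ buckets. Since $b\ge\Delta^{g/(g-1)}$, we have $\Delta/b\le b^{-1/g}$. So these are cell groups. ∎

## 5 Proof of the Partition Theorem

In this section $N\to\infty$, and posets have at most $\exp(N^{o(1)})$ marks. Logarithms and entropies are to base $N$ unless another base is shown. Inequalities between exponents hold up to an additive $o(1)$, which we omit, and we pass to subsequences freely.

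### 5.1 Populations and Speed

An *$N$-system* is a marked poset with a distribution on $N$-paths. A *sample* $\omega$ is a random path together with a uniformly random one of its segments. A *population* $E$ is a set of samples. Its *cost* is $e(E)=-\log\Pr[E]$, and $e(F\mid E)=e(F)-e(E)$ for $F\subseteq E$.

Fix a small constant $h$ with $1/h$ an integer. A *scale* is a multiple of $h$ in $[0,1]$. By discarding a random $o(1)$ fraction of each path, assume $N^h$ is an integer. At scale $a$, divide each path into $N^a$ equal *blocks*. Let $s_a(\omega)$ be the block containing $\omega$. It specifies the path, and we also view it as the segment between its ends.

We say that $E$ *achieves $x$ at scale $a$* if some ordering gives $s_a(\omega)$ volume at most $N^{-x}$ for all $\omega\in E$.

**Definition 11.** The *$\Lambda$-value* of a system is the supremum of $x-\Lambda e(E)$ over populations $E$ of cost at most $40$ that achieve $x$ at scale $1$. The *speed* $\gamma(\Lambda)$ is the infimum, over sequences of systems, of the lower limit of their values.

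The infimum is attained, by diagonalization. The speed is nonnegative, nonincreasing, and $40$-Lipschitz where finite. Thinness enters only through the first of the following two statements, which is proved in Appendix A.

**Lemma 12.** $\gamma(\Lambda)\ge4-40\Lambda$.

**Proposition 13.** $\gamma(\Lambda)\ge3$ for every $\Lambda>0$.

Call $E$ *regular* if, at each scale, all blocks meeting $E$ have the same number of children meeting $E$, up to a factor $2$. Pigeonholing from fine scales to coarse ones gives every population a regular subpopulation of relative cost $o(1)$.

For regular $E$, define the *loss* $\theta_E(a,a')\ge0$ so that a scale-$a$ block meeting $E$ has $N^{a'-a-\theta_E(a,a')}$ scale-$a'$ subblocks meeting $E$. Loss is additive over intervals. An *$a$-part* of $E$ is its intersection with a union of scale-$a$ blocks. If $F'$ is a regular subpopulation of an $a$-part $F$, then counting samples inside each block gives
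$$\theta_{F'}(a,a')\le\theta_E(a,a')+e(F'\mid F).\tag{1}$$

**Lemma 14 (Continuation).** Let $E$ be regular, and let $F$ be an $a$-part achieving $x$ at scale $a$. Fix $\Lambda$ and $\gamma'\le\min\{4,\gamma(\Lambda)\}$. There are populations $F=F_a\supseteq F_{a+h}\supseteq\cdots$, each costing at most $40h$ more than the last, such that $F_{a'}$ is an $a'$-part and achieves
$$x+\gamma'(a'-a)-4\theta_E(a,a')+\Lambda e(F_{a'}\mid F)$$
at scale $a'$.

*Proof.* It suffices to take one step. Put $d=h-\theta_E(a,a+h)$. If $d=o(1)$, keep $F$. Otherwise cut the ordering at resolution $2N^{-x}$, with a shift that leaves $s_a$ uncut for half of $F$.

Inside each cell, rescale $\mu$ by $N^x/2$. An uncut block, with a random fixed-size subset of its children meeting $E$, is a random $N^{d-o(1)}$-path. By Definition 11, some ordering of the cell achieves a further $\gamma'd+\Lambda e'$ at relative cost $e'\le40d$. The error is uniform over cells, since otherwise the worst cells would form a sequence violating the definition. Keep the cells with the most popular rounded $e'$, and concatenate the orderings. Finally, $\gamma'd\ge\gamma'h-4\theta_E(a,a+h)$. ∎

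*Proof of Theorem 7 using Proposition 13.* Given a sequence of systems, apply Lemma 14 to all samples from scale $0$, with $\gamma'=3$ and $\Lambda=6/\epsilon$. Stop as soon as $3a+\Lambda e(F_a)\ge3$. The cost is then at most $\epsilon/2+40h<\epsilon$ for small $h$, and all segments in $F_a$ have volume at most $N^{-3+o(1)}$. So there is no sequence of counterexamples. ∎

### 5.2 Nested Populations

Suppose for contradiction that $\gamma(\Lambda_1)<3-2\epsilon_0$ for some $\Lambda_1$ and $\epsilon_0>0$. We choose constants in this order: a large depth $L$; constants $K_b,\rho_b,W$ specified below; a small $\eta$; and finally $h$, dividing all relevant lengths. Hidden constants may depend on choices made before $\eta$, but on nothing later.

Let $\Lambda^*$ minimize $\gamma(\Lambda)+\eta\log_2\Lambda$ over $\Lambda\ge2^{-1/(4\eta)}$. Put $\gamma=\gamma(\Lambda^*)$ and $\Lambda_b=2^b\Lambda^*$. By Lemma 12, the objective is at least $3.25$ when $\Lambda\le1/80$. So for small $\eta$,
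$$\Lambda^*>1/80,\qquad\gamma\le3-\epsilon_0,\qquad\gamma(2^j\Lambda^*)\ge\gamma-j\eta\quad\text{for }j\ge-1/(5\eta).\tag{2}$$

Fix a sequence of systems whose $\Lambda^*$-values tend to $\gamma$. Call a population *admissible* if its cost is at most $1$. If an admissible $F$ achieves $x$ at a scale $a\ge1/2$, then
$$x\le\gamma a+\Lambda^*e(F).\tag{3}$$
Indeed, enlarge $F$ to a union of scale-$a$ blocks and continue to scale $1$ with multiplier $\Lambda^*$. The total cost stays below $40$, so the bound on the value applies.

**Definition 15.** A *level-$b$ frame* with *window* $J=[T,T+\tau]$, *lead* $g$ and *slack* $\sigma$ is a regular population $E$ of cost $O(\eta)/\Lambda^*$ such that:

- **(F1)** $E$ achieves $\gamma a+g-\sigma$ at every scale $a\in J$.
- **(F2)** If an admissible $F\subseteq E$ achieves $x$ at a scale $a\in J$, then $x\le\gamma a+g+\sigma+\Lambda_be(F\mid E)$.
- **(F3)** $\theta_E(T,T+\tau)\le\sigma$.

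To get a first frame, apply Lemma 14 to all samples, starting at scale $\eta$ with $x=0$ and multiplier $2\Lambda^*$. Then $F_a$ achieves $\gamma a-4\eta+2\Lambda^*e(F_a)$. Since $F_1$ has cost below $40$, the bound on the value gives $\Lambda^*e(F_1)\le4\eta$. By (1) and (3), regularizing $F_1$ gives a level-$0$ frame $E_0$ with window $[1/2,1]$, lead $0$ and slack $320\eta$.

The next lemma increases the lead while making the slack as small as we like.

**Lemma 16.** For every $b$ and $\kappa\ge b+2$ there is $K\ge2$ with the following property. Let $1/\rho$ be an even integer. Every level-$b$ frame with slack $\sigma=\kappa\eta\tau$ contains a level-$(b+1)$ frame with:

- a subwindow of length $\rho\tau$, and slack $K\rho\sigma$;
- lead between $g+40\sigma$ and $g+K\sigma$;
- relative cost at most $K\sigma/\Lambda^*$.

*Proof.* **Gaining a lead.** Let $j=\lceil100\kappa\rceil$. Continue $E$ from scale $T$ with multiplier $2^{-j}\Lambda^*$ and $\gamma'=\gamma+j\eta$. At scale $a$ and relative cost $e$, we achieve
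$$\gamma a+g-5\sigma+\big[j\eta(a-T)+2^{-j}\Lambda^*e\big].$$
Stop when the bracket first reaches $50\sigma$. This happens at a scale $T_1\le T+\tau/2$, and for small $h$ the bracket is then at most $51\sigma$. The resulting $T_1$-part $F$ achieves $\gamma T_1+g+45\sigma$. It satisfies $\Lambda_be(F\mid E)\le K'\sigma$, where $K'=51\cdot2^{j+b}$.

**Reducing the slack.** For $a\in[T+\tau/2,T+\tau]$, let $V(a)$ be the maximum of
$$x-\gamma a-g-\Lambda_{b+1}e(F'\mid F)$$
over admissible $F'\subseteq F$ achieving $x$ at scale $a$. We may take $F'$ to be an $a$-part. By (F2), this expression is at most $(K'+1)\sigma-\Lambda_be(F'\mid F)$. In particular, whenever it is nonnegative, $F'$ has cost $O(\eta)$ and remains admissible after one more step of Lemma 14.

Continuing from $a$ to $a'$ with multiplier $\Lambda_{b+1}$ lowers the expression by at most $(b+1)\eta(a'-a)+4\theta_E(a,a')$. Starting from $F$, this gives $V\ge40\sigma$. Starting from a maximizer, it shows that
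$$V(a)+(b+1)\eta a+5\theta_E(T,a)$$
increases by at least $\theta_E(a,a')$ between $a$ and $a'$. Its total increase is at most $(K'+7)\sigma$. So on some window $J'=[T',T'+\rho\tau]$, it increases by at most $\sigma_1=2\rho(K'+7)\sigma$.

On $J'$ the loss of $E$ is at most $\sigma_1$, and $V\le V(T')+\sigma_1$. Let $F'$ attain $V(T')$, achieving $\gamma T'+g'$. Then $40\sigma\le g'-g\le2(K'+1)\sigma$. Every admissible $F''\subseteq F'$ achieving $x$ at a scale $a\in J'$ satisfies
$$x\le\gamma a+g'+\sigma_1+\Lambda_{b+1}e(F''\mid F').\tag{4}$$

**Keeping the lead.** Continue $F'$ across $J'$ with multiplier $2\Lambda_{b+1}$. At scale $a$ and relative cost $e$, we achieve $\gamma a+g'-5\sigma_1+2\Lambda_{b+1}e$. By (4), $\Lambda_{b+1}e\le6\sigma_1$ at every step. Regularize the final population. By (1), (2) and (4), it is a frame with lead $g'$ and slack $500\sigma_1$. Take $K=1000(K'+7)$. ∎

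### 5.3 A Tree of Paths

**Classes.** Starting from $E_0$, build *classes* at levels $1,\dots,L$. Within each level-$b$ class, repeat the following until half its probability is used: regularize the unused part, which is again a frame, and extract a child by Lemma 16. Among all children at this level, keep those with the most popular window and rounded lead.

The level-$b$ classes are disjoint and share a lead $g_b$ and a slack $\sigma_b$, which is a constant multiple of $\eta$. Let $K_b,\rho_b$ be the constants used at level $b$. Since $K_{b+1}$ does not depend on $\rho_b$, we can arrange $K_{b+1}\sigma_{b+1}\le\sigma_b/1000$. For $b<L$, it follows that
$$40\sigma_b\le g_L-g_b\le2K_b\sigma_b,$$
and that a level-$b$ class contains at most $N^{2K_b\sigma_b/\Lambda^*}$ level-$L$ classes.

Let $J$ be the level-$L$ window and $\Omega$ the union of the level-$L$ classes. Then $e(\Omega\mid E_0)=o(1)$, and we will shrink $\Omega$ several times at cost $o(1)$. Write $U_b(\omega)$ for the level-$b$ class of $\omega$, and $U=U_L$. The value of a partition at $\omega$ is the cell containing the first point of its segment.

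**Partitions.** For a level-$b$ class $E$ and $m\in J$, define $\mathcal P_{E,m}$ by refining its parent's partition at scale $m$. Cut each cell along the ordering from (F1), at resolution $N^{-(\gamma m+g_b-2\sigma_b)}$. At level $0$, cut the whole poset.

For a sample of $E$, the block $s_m$ is cut with probability $o(1)$. Fix good shifts and discard the affected samples. Let $\phi^U_m$ be the join of $\mathcal P_{U,m'}$ over $m'\le m$ in $J$. Put $\lambda_b=200K_b\sigma_b$ for $b<L$, and $\lambda_L=0$.

**Claim 17.** After shrinking $\Omega$, the following hold whenever the scales lie in $J$.

1. If $U'\subseteq U_b(\omega)$ is a level-$L$ class, then $\phi^{U'}_m$ does not cut $s_{m+\lambda_b}(\omega)$.
2. There are successively finer ordered partitions $t_a$ such that $t_a$ does not cut $s_a(\omega)$ for $\omega\in\Omega$. Given the path and the value of $t_a$, there are only $N^{o(1)}$ possibilities for $s_a(\omega)$.

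*Proof.* Part 1 is immediate for $b=L$. For $b<L$, the block $s_m$ lies in a single cell of each $\mathcal P_{U_b,m'}$ with $m'\le m$. Each $\mathcal P_{U',m'}$ splits such a cell into at most $N^{g_L-g_b+2\sigma_b}$ cells. Summing over $U'$ and $m'$, at most $N^{165K_b\sigma_b}$ subblocks at scale $m+\lambda_b$ are cut. By (F3), each has conditional probability at most $N^{-\lambda_b+\sigma_b}$ within the class. So a polynomially small fraction of each class fails, and we discard it.

For part 2, fix any ordering. By (3), almost all samples of $\Omega$ have blocks of volume at least $N^{-4}$. Pigeonhole so that, for each $a$, these volumes agree within a factor $2$. Cut at a resolution $\log_2N$ times larger, and discard samples whose block is cut. A cell now contains $O(\log_2N)$ surviving scale-$a$ blocks of any path. Take joins over successive scales. ∎

Let $Q_m$ be the join of $t_m$ and all the partitions $\phi^U_m$. Since $H(U)\le2K_0\sigma_0/\Lambda^*$, the chain rule gives a window $[m_0,m_0+W]\subseteq J$ on which, under the law of $\Omega$,
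$$I(U;Q\mid Q_{m_0})\le\xi:=\frac{2K_0\sigma_0W}{\Lambda^*|J|},\qquad\text{where }Q=Q_{m_0+W}.$$
Choose $W$ dividing $|J|$ and so small that $3\xi<\sigma_{L-1}/\Lambda_L$. This choice does not depend on $\eta$ or $\Lambda^*$.

Put $w=\sigma_{L-1}/2$. The *stages* are the scales $m_0+\lambda_0+iw$ in $[m_0+\lambda_0,m_0+W-\lambda_0]$. They span length $W-O(\eta)$.

**Claim 18.** After shrinking $\Omega$, the following holds for every $b<L$ and every stage $m$. If $\omega,\omega'\in\Omega$ are sampled conditionally independently given $(Q,U_b)$, then with probability $1-o(1)$ the partition $\phi^{U(\omega')}_m$ cuts $s_{m+\sigma_b}(\omega)$.

*Proof.* Let $P$ be the current law. Keep the samples with $P(U\mid Q)\le N^{2\xi}P(U\mid Q_{m_0})$. By Markov's inequality these form a set $\Omega'$ of probability at least $1/2-o(1)$.

Except with probability $O(N^{-\xi})$, we have $P(U_b,\Omega'\mid Q)\ge N^{-\xi}P(U_b\mid Q_{m_0})$. Dividing, the new conditional law of $U$ given $(Q,U_b)$ is at most $N^{3\xi}P(\,\cdot\mid Q_{m_0},U_b)$. So, at a cost of a factor $N^{3\xi}$, we may draw $U(\omega')$ from the latter law.

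Make these draws in advance, one for each level-$b$ class $E$ and each cell of $Q_{m_0}$. For a given $E$, refine each cell by its drawn partition $\phi^{U'}_m$. By Claim 17, $Q_{m_0}$ does not cut $s_{m+\sigma_b}$. Hence the samples violating the claim achieve $\gamma m+g_L-2\sigma_L$ at scale $m+\sigma_b$. By (F2), their relative probability in $E$ is at most $N^{-10\sigma_b/\Lambda_b}$. This outweighs $N^{3\xi}$. ∎

**Sampling the tree.** Take a tree of depth $L$ and large constant arity. Draw $Q$ from $\Omega$. At each node of depth $b$, draw $U_b$ conditionally on $Q$ and its parent's class. At each leaf $\ell$, draw a sample $\omega^\ell$ conditionally on $Q$ and its class, and write $\phi^\ell_m$ for its partitions.

Every leaf has the law of $\Omega$. All leaf samples have the same value under every partition included in $Q$.

Let $c_{\ell\ell'}(m)$ be the least scale at which $\phi^{\ell'}_m$ does not cut the block of $\omega^\ell$. It is nondecreasing in $m$. If the lowest common ancestor of $\ell,\ell'$ has depth $b$, then with probability $1-o(1)$,
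$$m+\sigma_b<c_{\ell\ell'}(m)\le m+\lambda_b\quad\text{at all stages}.\tag{5}$$

Color each pair $\ell<\ell'$ by the functions $(c_{\ell\ell'},c_{\ell'\ell})$. The number of colors is constant. For large arity, there is a complete binary subtree of depth $L$ in which the color depends only on the lowest common ancestor.

This is a standard Ramsey argument. Any coloring of the leaves of a wide enough tree has a monochromatic subtree of prescribed arity. Take two children of the root. Color the leaves under the second by their vectors of colors against a bounded subtree under the first, and pass to a monochromatic subtree. Then do the same under the first, and recurse.

Thus some fixed binary subtree satisfies (5) and has a fixed coloring of this kind with constant probability. Keep only this subtree. Condition on this event and on the most likely list of its $2^L$ leaf classes. Call the resulting event $\mathcal E_0$. Its cost is $O(\eta)/\Lambda^*$, and all the $\phi^\ell_m$ are now fixed partitions.

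For an internal node $v$, let $a_v(m)$ be the larger of the two values $c_{\ell\ell'}(m)$ for pairs separated at $v$. For a leaf, put $a_v(m)=m$. If $u$ is a child of a node $v$ of depth $b$, and $\ell,\ell'$ are separated at $v$, then
$$a_u(m+w)\le m+w+\lambda_{b+1}<c_{\ell\ell'}(m)\le a_v(m).\tag{6}$$

Let $\Phi^v_m$ be the tuple of values of $\phi^\ell_m$ over leaves $\ell$ under $v$. Let $\mathcal C_v(m)$ be the cell specified by $(\Phi^v_m,t_{a_v(m)})$. It contains $s_{a_v(m)}(\omega^\ell)$ for every such leaf.

Finally, restrict to an event $\mathcal E\subseteq\mathcal E_0$ of relative cost $o(1)$ on which the following are constant up to $o(1)$:
$$x_v(m)=-\log\mu(\mathcal C_v(m)),\qquad d_\ell(a)=-\log\Pr[s_a(\omega^\ell)\mid\text{path of }\omega^\ell,\ \mathcal E_0].$$
This is possible because both are bounded with probability $1-o(1)$, the first by (3). The resolution of $\mathcal P_{U,m}$ and (3) give
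$$x_v(m)=\gamma m\pm O(\eta).\tag{7}$$

Under any reweighting of $\mathcal E$ with density $N^{o(1)}$, the blocks of $\omega^\ell$ satisfy
$$H(s_{a'}\mid s_a)=d_\ell(a')-d_\ell(a)\ge a'-a-O(\eta).\tag{8}$$
The equality holds because the relative entropy from $\mathcal E_0$ is $o(1)$. The inequality holds because $\omega^\ell$ has density at most $N^{O(\eta)}$ with respect to an unconditioned sample.

### 5.4 Three Dimensions

We use the following inequality, proved in Appendix B. It is stated in bits.

**Lemma 19.** For every $\zeta>0$ there is $C_\zeta$ such that the following holds. Let $p,q\in\{1,\dots,M'\}$, $t\in\{1,\dots,M''\}$ and $C,Y_1,Y_2$ be discrete random variables. Suppose that:

- given $C$, the value $t$ is fixed and $(p,q)$ is uniform on $M$ points that increase strictly in both coordinates;
- given $Y_1$, the value $p$ is fixed and the support of $(t,q)$ is a chain;
- given $Y_2$, the value $q$ is fixed and the support of $(t,p)$ is a chain.

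Then
$$H(p,q,t)\ge\log M+H(t\mid Y_1)+H(t\mid Y_2)-H(t\mid Y_2,p)-\zeta\log(M'M'')-C_\zeta\log\frac{2M'}M.$$

**Heights.** Fix consecutive stages $m$ and $m'=m+w$, and put $\Delta x_v=x_v(m')-x_v(m)$. Comparing measures, each cell $\mathcal C_v(m)$ contains at most $N^{\Delta x_v}$ cells $\mathcal C_v(m')$ that occur on $\mathcal E$.

An *arena* of $v$ is a value of $(\Phi^v_m,t_{a_v(m')})$. Given an event, let $N^{Z_v}$ be the largest length of a *strict chain*: a sequence of tuples $\Phi^v_{m'}$ that occur in one arena and increase strictly in every coordinate. Clearly $Z_v\le\Delta x_v$.

If $u$ is a child of $v$, then (6) shows that $\mathcal C_v(m)$ lies in a single arena of $u$. Strict chains project to strict chains, so $Z_v\le Z_u$. Let $Z_v^+$ be the larger height of the two children.

Choose an event $\mathcal E_m\subseteq\mathcal E$ such that no subevent with half its probability lowers any $Z_v$ by more than $h$. Heights are bounded, so a constant number of halvings suffices. From now on, heights at stage $m$ refer to $\mathcal E_m$.

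The average height at a given depth increases from the root to the leaves. By (7), its sum over all stages is at most $4W$ at the leaves. Hence there is an internal node $v$, other than the root, with
$$\sum_m(Z_v^+-Z_v)\le\frac{8W}{L-1}.\tag{9}$$
Fix this node. Choose leaves $\ell_1,\ell_2$ under its children $v_1,v_2$, and a leaf $\ell_0$ under its sibling. Write $c(m)$ for the common value of $c_{\ell_0\ell}(m)$ over leaves $\ell$ under $v$. Put
$$\Delta_0=d_{\ell_0}(c(m'))-d_{\ell_0}(c(m)),\qquad\Delta_i=d_{\ell_i}(a_v(m'))-d_{\ell_i}(a_v(m))\quad(i=1,2).$$

**Claim 20.** At every stage, $Z_v\ge\Delta_0-h$.

*Proof.* Assume $c(m')>c(m)$, as otherwise $\Delta_0=0$. By (6), applied at the parent of $v$, each block $s_{c(m)}(\omega^{\ell_0})$ lies in one arena of $v$. By (8), one such block has at least $N^{\Delta_0-h}$ subblocks at scale $c(m')-h$ that occur on $\mathcal E_m$. Each of these is cut by every $\phi^\ell_{m'}$ with $\ell$ under $v$. Samples from every second subblock form a strict chain. ∎

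**Claim 21.** At every stage,
$$(1+2\zeta)\Delta x_v\ge Z_v+\Delta_1+\Delta_2-(C_\zeta+\zeta)(Z_v^+-Z_v)-(C_\zeta+2)h.$$

*Proof.* **The chain.** Put $M=\lceil N^{Z_v-h}\rceil$. Start with the distribution of $\mathcal C_v(m')$ on $\mathcal E_m$. While half its mass remains, the remaining support contains a strict chain of length $M$, by the choice of $\mathcal E_m$. Remove equal mass from its members until one is exhausted.

The removed mass defines a reweighting of $\mathcal E_m$ with density at most $2$. It also defines a random strict chain $C$ on which the current cell is uniform. Work under this law, conditionally on $\mathcal C_v(m)$.

**The coordinates.** By symmetry, assume $a_v(m')=c_{\ell_2\ell}(m')$ for the leaves $\ell$ under $v_1$. Let $p$ be the length of the longest strict chain in the arena of $v_1$ that ends coordinatewise at or below the current tuple $\Phi^{v_1}_{m'}$. Define $q$ likewise from $v_2$.

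Both coordinates are monotone in their tuples, and increase strictly when all entries do. Both are at most $M'=N^{Z_v^+}$. Let $t$ be the rank of $t_{a_v(m')}$ among its at most $M''=N^{\Delta x_v}$ possible values. Then $C$ satisfies the first condition of Lemma 19.

**The two paths.** Let $Y_i=s_{a_v(m)}(\omega^{\ell_i})$, which determines $\mathcal C_v(m)$. By (6), it also determines $\Phi^{v_i}_{m'}$. Samples on one path are ordered, so the other two conditions hold. By Claim 17(2) and (8), $H(t\mid Y_i)\ge\Delta_i$.

Every block of $\omega^{\ell_2}$ at scale $a_v(m')-h$ is cut by all partitions $\phi^\ell_{m'}$ under $v_1$. So at most two such blocks share a value of $(Y_2,p)$, and $H(t\mid Y_2,p)\le h$.

Finally, $(p,q,t)$ is a function of $\mathcal C_v(m')$, so its conditional entropy is at most $\Delta x_v$. Apply Lemma 19, average over $\mathcal C_v(m)$, and use $Z_v\le\Delta x_v$. ∎

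*Proof of Proposition 13.* Sum Claims 20 and 21 over the stages. Each of $\Delta_0,\Delta_1,\Delta_2$ telescopes to at least $W-O(\eta)$, by (5) and (8). Using (7) and (9), we obtain
$$(1+2\zeta)\gamma W\ge3W-(C_\zeta+\zeta)\frac{8W}{L-1}-O(\eta)-O(h/w).$$
Take $\zeta=\epsilon_0/20$ and $L$ large in terms of $\zeta$. Then take $\eta$ small relative to $W$, and $h$ small relative to $w$. This contradicts $\gamma\le3-\epsilon_0$. ∎

## Appendix A: Proof of Lemma 12

We build a random ordered partition in eight rounds. After $j$ rounds, *active* cells have measure at most $N^{-j/2}$, and *finished* cells have measure at most $N^{-4}$. Initially the whole poset is active.

In an active cell $B$, let $\nu$ be the restriction of $N^{j/2}\mu$ to $B$. Bucket its elements by $\lfloor N^{1/2}\nu\{z:z\ge v\}\rfloor$. Call $v$ *light* if the marks below it in its bucket have $\nu$-measure at most $N^{-4}$. Light elements form a down-set in each bucket. Now toss a fair coin.

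- **Heads.** Divide $B$ into the light and non-light parts of its buckets. Apply Lemma 6 to the light parts. The resulting cells are finished.
- **Tails.** Choose a uniformly random mark $a\in B$. The set $S=\{v\in B:v\ge a,\ \nu[a,v]\le N^{-1/2}\}$ is convex, so it is a cell of an ordered partition of $B$. Apply Lemma 6 to $S$. The resulting cells are active in the next round.

Consider a path with $N^{1-o(1)}$ consecutive segments in $B$. If the first half of this stretch is light, then on heads it is cut only $N^{1/2+o(1)}$ times, with high probability. So $N^{1-o(1)}$ segments lie in finished cells.

Otherwise, the first half contains a non-light point $u$. On tails, with probability at least $N^{-4}$, the mark $a$ is below $u$ in its bucket. For a later point $v$, thinness implies that every mark in $[a,v]$ is above $a$ but not above $u$. Hence $\nu[a,v]\le N^{-1/2}$, and the second half lies in $S$. With high probability it is cut $N^{o(1)}$ times, so an active cell receives $N^{1-o(1)}$ consecutive segments.

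After eight rounds, active cells also have measure at most $N^{-4}$. Thus, with probability $N^{-32-o(1)}$, the path has $N^{1-o(1)}$ segments in cells of this measure. By averaging, some population of cost at most $33$ achieves $4$. ∎

## Appendix B: Proof of Lemma 19

Logarithms here are to base $2$. Fix a large integer $k$ depending on $\zeta$. In this appendix $O(\cdot)$ hides absolute constants, and $O_k(\cdot)$ hides constants depending on $k$.

Replace $C$ by a random subchain containing the current point, so that $M=2^{kr}$ for an integer $r$. This loses at most $k$ in $\log M$. Put $\Gamma=\log(2M'/M)$.

**The chain is straight at most scales.** Let $I_i$ be the block of $2^{k(r-i)}$ consecutive chain points containing the current point. Assign each chain point the interval from its $p$-value to the next one, extending the first down to $1$ and the last up to $M'+1$. Let $\alpha_i$ be the total length assigned to $I_i$. Define $\beta_i$ likewise using $q$.

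The sequence $2^{ki}\alpha_i$ is a martingale, with $\alpha_0=M'$ and $\alpha_r\ge1$. Therefore
$$\sum_i\mathbb E\log\frac{\alpha_i}{2^k\alpha_{i+1}}+\mathbb E\log\alpha_r\le\Gamma,\tag{10}$$
and each term is nonnegative. The same holds for $\beta$.

Call $I_i$ *good* if all its children have both widths within a factor $1\pm2^{-k}$ of $2^{-k}\alpha_i$ and $2^{-k}\beta_i$. By strict concavity of the logarithm and (10), the expected number of bad steps is $O_k(\Gamma)$.

Round $2^{ki}\alpha_i$ down to a power of $1+2^{-k}$, and call the result $2^{ki}\hat\alpha_i$. Define $\hat\beta_i$ likewise. The rounding exponent changes by $O(1)$ in a good step. Its expected total absolute change in bad steps is $O_k(\Gamma)$, by (10) and $\alpha_{i+1}\le\alpha_i$. An integer variable $Z$ has entropy at most $O(1)+\mathbb E|Z|$. So all the rounded widths together have entropy $O(r)+O_k(\Gamma)$.

**Matching the scales of $t$.** Write $t^{[j]}$ for the first $j$ of the $m=\lceil\log M''\rceil$ bits of $t-1$. Let $j_i$ be the least $j$ such that, among support points with the current prefix $t^{[j]}$:

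- $q$ varies by at most $\beta_i$ along $Y_1$, and
- $p$ varies by at most $\alpha_i$ along $Y_2$.

Put $j_i=m$ if there is no such $j$. Then $0=j_0\le j_1\le\dots\le j_r$. Whenever $j_i>0$, record which condition fails at $j_i-1$.

Let $\Sigma$ consist of the rounded widths, the $j_i$, and these records. There are at most $\binom{m+r}r$ sequences $(j_i)$, so
$$H(\Sigma)\le\zeta m/4+O(r\log(2/\zeta))+O_k(\Gamma).\tag{11}$$

Until the last paragraph, all entropies are conditioned on $\Sigma$. Put $t_i=t^{[j_i]}$ and
$$\mathcal A_i=\big(\lfloor p/\hat\alpha_i\rfloor,\ \lfloor q/\hat\beta_i\rfloor,\ t_i\big).$$
Note that $H(\mathcal A_i\mid\mathcal A_{i+1})=O(1)$. For step $i$, define
$$y=\lfloor p/\hat\alpha_{i+1}\rfloor-\lfloor q/\hat\beta_{i+1}\rfloor,\qquad A=(y,t_{i+1}).$$
Then $H(\mathcal A_{i+1}\mid\mathcal A_i)=H(\mathcal A_{i+1}\mid\mathcal A_i,A)+H(A\mid\mathcal A_i)$. We bound the two terms separately.

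**The chain's contribution.** Fix $C$ and a good block $I_i$. On its $s$-th child, both $p/\hat\alpha_{i+1}$ and $q/\hat\beta_{i+1}$ equal a constant plus $s+O(1)$. Also $t$ is fixed. So $(\mathcal A_i,A)$ takes $O(1)$ values, while $\mathcal A_{i+1}$ determines the child up to $O(1)$ choices. Hence
$$H(\mathcal A_{i+1}\mid\mathcal A_i,A)\ge H(I_{i+1}\mid C,I_i)-O(1)-k\Pr[I_i\text{ is bad}].\tag{12}$$

**The two paths' contribution.** Condition also on $\mathcal A_i$, and resample $Y_1,Y_2$ independently given $A$. Conditional independence gives $I(A;Y_1,Y_2)\le I(A;Y_1)+I(A;Y_2)$, that is,
$$H(A)\ge H(A\mid Y_1)+H(A\mid Y_2)-H(A\mid Y_1,Y_2).$$
Since $H(y\mid t_{i+1},Y_1,Y_2)\le H(y\mid t_{i+1},Y_1)$, this implies
$$H(A)\ge H(t_{i+1}\mid Y_1)+H(t_{i+1}\mid Y_2)-H(t_{i+1}\mid Y_1,Y_2).$$

We claim that the last entropy is at most $2$. As $t$ increases, $y$ is nonincreasing along $Y_1$ and nondecreasing along $Y_2$. So if the values of $A$ common to both include two different prefixes $t_{i+1}$, they all have the same $y$.

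Suppose the condition recorded as failing at $j_{i+1}-1$ is that of $Y_2$; the other case is symmetric. Each common value occurs at a point of $Y_2$ in a prefix interval of level $j_{i+1}-1$ on which $p$ varies by more than $\hat\alpha_{i+1}$. But these points all have the same $\lfloor p/\hat\alpha_{i+1}\rfloor$. If there were three such prefix intervals, monotonicity would confine the middle one to a smaller range of $p$. So there are at most two intervals and four values of $t_{i+1}$, proving the claim.

If $j_i<m$, then $(Y_e,t_i)$ determines $\mathcal A_i$ up to $O(1)$ choices, for $e=1,2$. If $j_i=m$, there are no further bits of $t$. In either case, restoring the conditioning on $\mathcal A_i$ gives
$$H(A\mid\mathcal A_i)\ge H(t_{i+1}\mid Y_1,t_i)+H(t_{i+1}\mid Y_2,t_i)-O(1).\tag{13}$$

**Summing.** Adding (12) and (13) over $i$ yields
$$H(\mathcal A_r)\ge H(I_r\mid C)+H(t_r\mid Y_1)+H(t_r\mid Y_2)-O(r)-O_k(\Gamma).$$
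The definition of $j_r$ and (10) give
$$H(p,q,t\mid\mathcal A_r)\ge H(t\mid Y_1,t_r)-O(1),\qquad H(t\mid Y_2,t_r)\le H(t\mid Y_2,p)+O(\Gamma).$$

Combine these three inequalities and remove the conditioning on $\Sigma$, at a cost of at most $3H(\Sigma)$. Since $H(I_r\mid C)=\log M$ without that conditioning,
$$H(p,q,t)\ge\log M+H(t\mid Y_1)+H(t\mid Y_2)-H(t\mid Y_2,p)-3H(\Sigma)-O(r)-O_k(\Gamma).$$
Finally $r\le(\log M')/k$, so (11) gives the lemma for large enough $k$. ∎
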